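\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\bB}{\mathbb{B}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\E}{\mathcal{E}}
\renewcommand{\H}{\mathcal{H}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\X}{\mathcal{X}}
\renewcommand{\phi}{\varphi}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\ol}{\overline}

\begin{document}
\title{Hyperinvariant subspaces for non-stable contractions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a non-scalar contraction on Hilbert space has a non-trivial hyperinvariant subspace unless both its powers and those of its adjoint tend strongly to zero. This settles the case left open by a theorem of Sz.-Nagy and Foias. The result holds for all power bounded operators on reflexive Banach spaces. We also obtain invariant subspaces for several classes of commuting row contractions whose minimal co-extension has a spherical unitary part.
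\end{abstract}

\maketitle

\section{Introduction}

A contraction $T$ on a Hilbert space is \emph{stable} if $T^n\to0$ strongly, and it is of \emph{class $C_{00}$} if both $T$ and $T^*$ are stable. Sz.-Nagy and Foias showed that if \emph{neither} $T$ nor $T^*$ is stable, then $T$ is a scalar or has a non-trivial hyperinvariant subspace \cite[Theorem II.5.4]{NF}. Their theorem covers power bounded operators, and Colojoar\u a and Foias extended it to reflexive Banach spaces \cite{CF}. Whether \emph{one} of the two conditions suffices has been a central question of the subject since the 1960s. It is a question even for contractions, and even if one only asks for an invariant subspace (see \cite[Chapter XII]{Beauzamy}, \cite{Kerchy}, \cite{Kubrusly}).

Many partial answers are known. Beauzamy \cite{Beauzamy} and Atzmon \cite{Atzmon}, following Wermer \cite{Wermer}, obtained hyperinvariant subspaces from growth conditions on backward orbits. Brown, Chevreau and Pearcy \cite{BCP} found invariant subspaces for contractions whose spectrum contains the unit circle. K\'erchy \cite{Kerchy} reduced the question for contractions to the so-called quasianalytic ones. The work closest to ours is that of Esterle \cite{Esterle}, who treated dissymmetric weighted shifts by finding a singular inner function $\theta$ for which $\theta(T)$ does not have dense range. Gamal' gave further sufficient conditions for this to happen \cite{Gamal19}, and recently settled the case of subnormal contractions \cite{Gamal26}.

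We answer the question in full: \emph{a non-scalar power bounded operator on a reflexive Banach space which is not of class $C_{00}$ has a non-trivial hyperinvariant subspace.} For contractions we keep Esterle's idea of solving an equation $\theta(T)^*\xi=y$ in two ways, once with the Taylor series of $1/\theta$ and once with its boundary values. The difficulty is that $\|T^{*n}y\|$ may tend to zero arbitrarily slowly. We overcome it by building $\theta$ from a lacunary Riesz product, so that $1/\theta$ is a sum of bounded pieces whose orders of vanishing at the origin can be chosen \emph{after} their sizes are known. A power bounded operator need not have an $H^\infty$ functional calculus, and it requires a second construction, which takes place in the Wiener algebra.

The same question arises in several variables. A commuting row contraction has a co-extension made of a multiple of the $d$-shift and a spherical unitary. Clou\^atre and Davidson \cite{CD} showed that the spherical unitary determines whether there is a weak-$*$ continuous functional calculus, and they point to the invariant subspace problem as a major use of that calculus in one variable. Here we ask whether the mere presence of the spherical unitary yields invariant subspaces. Eschmeier \cite{Eschmeier} proved a multivariate version of the Sz.-Nagy--Foias theorem, again with two non-stability conditions. We show that one is enough for large classes of tuples.

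The paper is arranged as follows. Section \ref{S:prelim} collects background material. Section \ref{S:inner} treats contractions by means of singular inner functions (Theorem \ref{T:inner}). In Section \ref{S:power} we show that a non-scalar power bounded operator on any Banach space has a non-trivial hyperinvariant subspace as soon as it has a non-zero bounded two-sided orbit (Theorem \ref{T:main}), and we deduce the main result (Corollary \ref{C:main}). Section \ref{S:row} deals with commuting row contractions (Theorems \ref{T:row} and \ref{T:polybdd}, Corollary \ref{C:row}).

\section{Preliminaries and background}\label{S:prelim}

\subsection{Orbits of power bounded operators}

All spaces are complex and all subspaces are closed. A subspace is \emph{hyperinvariant} for an operator, or for a commuting tuple, if it is invariant for every operator commuting with it. A tuple is \emph{scalar} if each entry is a multiple of the identity.

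Let $S$ be an operator on a Banach space $\X$. It is \emph{power bounded} if $\sup_{n\ge0}\|S^n\|<\infty$. A \emph{bounded orbit} of $S$ is a bounded sequence $(x_n)_{n\in\bZ}$ with $Sx_n=x_{n+1}$ for all $n\in\bZ$. The next fact is standard.

\begin{lemma}\label{L:orbit}
Let $S$ be power bounded, and let $x$ be a vector such that $S^nx$ does not tend to $0$. Then $S^*$ has a bounded orbit $(y_n)$ with $y_0(x)\ne0$.
\end{lemma}

\begin{proof}
Power boundedness gives $c=\inf_n\|S^nx\|>0$. Choose unit functionals $f_n$ with $f_n(S^nx)=\|S^nx\|$, and fix a free ultrafilter on the positive integers. For $k\in\bZ$, let $y_k$ be the weak-$*$ limit in $n$ of $S^{*(n+k)}f_n$ along this ultrafilter. Then $(y_k)$ is a bounded orbit of $S^*$ and $y_0(x)\ge c$.
\end{proof}

Let $\W$ be the Wiener algebra on the unit circle $\bT$, with norm $\|a\|_\W=\sum_n|\hat a(n)|$. Let $P_+$ and $P_-$ be the projections onto the frequencies $n\ge0$ and $n<0$, and put $\W_+=P_+\W$. The Cauchy--Schwarz inequality gives
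\begin{equation}\label{E:wiener}
\|a\|_\W\le\|a\|_\infty+2\|a'\|_\infty\qquad(a\in C^1(\bT)).
\end{equation}
We also use Wiener's theorem that an element of $\W$ which vanishes at a point is a limit in $\W$ of functions vanishing near that point \cite{Katznelson}.

If $S$ is power bounded, then $\theta\mapsto\theta(S)=\sum_n\hat\theta(n)S^n$ is a bounded homomorphism on $\W_+$. A bounded orbit $(x_n)$ defines a bounded linear map
\begin{equation}\label{E:J}
J:\W\to\X,\qquad J(a)=\sum_{n\in\bZ}\hat a(n)x_n,
\end{equation}
and $\theta(S)J(a)=J(\theta a)$ for $\theta\in\W_+$ and $a\in\W$.

\subsection{Dilation of commuting row contractions}\label{SS:dilation}

Let $\bB_d$ and $\bS_d$ be the open unit ball and the unit sphere of $\bC^d$. For a commuting tuple $T=(T_1,\dots,T_d)$ on a Hilbert space $\H$, write $T^*=(T_1^*,\dots,T_d^*)$ and
\[
N_n(T,x)=\sum_{|\alpha|=n}\frac{n!}{\alpha!}\|T^\alpha x\|^2\qquad(x\in\H).
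\]
The tuple is a \emph{row contraction} if $\sum_kT_kT_k^*\le I$. In that case $N_n(T^*,x)$ decreases with $n$, and $T$ is \emph{pure} if the limit is $0$ for every $x$. A \emph{spherical unitary} is a commuting tuple $U$ of normal operators with $\sum_kU_kU_k^*=I$. Let $M_z$ be the tuple of coordinate multipliers on the Drury--Arveson space $H^2_d$. The following theorem is due to M\"uller and Vasilescu \cite{MV} and Arveson \cite{Arveson}.

\begin{theorem}\label{T:dilation}
Let $T$ be a commuting row contraction on $\H$. There are a Hilbert space $\E$, a spherical unitary $U$ on a space $\K$, and an embedding $\H\subset(H^2_d\otimes\E)\oplus\K$ such that
\[
T_k^*=\big((M_{z_k}\otimes I)\oplus U_k\big)^*\big|_\H\qquad(1\le k\le d).
\]
Moreover, $\lim_nN_n(T^*,x)=\|P_\K x\|^2$ for all $x\in\H$.
\end{theorem}

Call $x\in\H$ a \emph{boundary vector} if $x=P_\H h\ne0$ for some unit vector $h\in\K$. Thus $T$ has a boundary vector exactly when it is not pure. Identify the reducing subspace for $U$ generated by $h$ with $L^2(\mu)$, where $\mu$ is a probability measure on $\bS_d$. Restricting $P_\H$ to it gives a contraction
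\begin{equation}\label{E:Y}
Y:L^2(\mu)\to\H,\qquad Y1=x,\qquad T_kYg=Y(z_kg).
\end{equation}

When $d=1$, purity means that $T^*$ is stable. We may then take $\H\subset H^2\otimes\E$, and the Sz.-Nagy--Foias functional calculus is given by $f(T)x=P_\H(fx)$ for $f\in H^\infty$. It is contractive, multiplicative and weak-$*$ continuous, and each $f(T)$ commutes with the commutant of $T$.

\section{Pure contractions and singular inner functions}\label{S:inner}

We begin with the function theoretic construction. Normalized Lebesgue measure on $\bT$ is denoted by $m$.

\begin{lemma}\label{L:riesz}
Let $A>0$, and let $(\varepsilon_n)$ be a sequence of non-negative numbers tending to $0$. There are a singular inner function $\theta$ and invertible elements $\phi_0=e^A,\phi_1,\phi_2,\dots$ of the disc algebra such that:
\begin{enumerate}
\item[\rm(i)] $\|1/\phi_k\|_\infty\le1$, and $1/\phi_k\to\theta$ in $H^2$;
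\item[\rm(ii)] $\phi_{k+1}-\phi_k=z^{n_k}g_k$, where $g_k\in H^\infty$ and $\sum_{k\ge0}\varepsilon_{n_k}\|g_k\|_\infty\le1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose positive integers $L_1,L_2,\dots$ inductively, with $L_{k+1}\ge3L_k$, so that the numbers $n_k=L_{k+1}-(L_1+\dots+L_k)$ satisfy
\[
2\exp(2^{k+1}A)\,\varepsilon_{n_k}\le2^{-k-1}\qquad(k\ge0).
\]
Put $Q_0=1$ and $Q_k(e^{is})=\prod_{j\le k}(1+\cos L_js)$. By Zygmund's theorem on Riesz products \cite[Chapter V, \S7]{Zygmund}, the measures $Q_k\,dm$ converge weak-$*$ to a singular probability measure $\nu$. Define
\[
F_k(z)=\int_\bT\frac{\zeta+z}{\zeta-z}Q_k(\zeta)\,dm(\zeta),\qquad
\theta(z)=\exp\Big(-A\int_\bT\frac{\zeta+z}{\zeta-z}\,d\nu(\zeta)\Big),
\]
and put $\phi_k=\exp(AF_k)$.

Each $F_k$ is a polynomial with $0\le\Re F_k\le2^k$ on the closed disc. Hence $1\le|\phi_k|\le\exp(2^kA)$. The functions $1/\phi_k$ converge to $\theta$ pointwise, and so weakly in $H^2$. Since $\|1/\phi_k\|_2\le1=\|\theta\|_2$, they converge in norm. This proves (i).

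The function $Q_{k+1}-Q_k=Q_k\cos L_{k+1}s$ has no frequency of absolute value less than $n_k$. Thus $F_{k+1}-F_k$, and with it $\phi_{k+1}-\phi_k$, is divisible by $z^{n_k}$. The quotient $g_k$ satisfies $\|g_k\|_\infty\le2\exp(2^{k+1}A)$, which gives (ii).
\end{proof}

For a contraction $T$, let $X$ be the positive square root of the strong limit of $T^{*n}T^n$. Then $\|Xx\|=\lim_n\|T^nx\|$, so that the kernel of $X$ is
\[
\H_0=\{x\in\H:T^nx\to0\}.
\]
The next lemma is well known, and we include a proof for convenience.

\begin{lemma}\label{L:isom}
If $T$ is a pure contraction and $\theta$ is inner, then $\|X\theta(T)x\|=\|Xx\|$ for all $x\in\H$.
\end{lemma}

\begin{proof}
Since $T^*X^2T=X^2$, the number $\langle XT^jx,XT^kx\rangle$ depends only on $j-k$. By Herglotz's theorem there is a positive measure $\mu_x$ on $\bT$ such that, for all $p$ in the disc algebra,
\[
\int|p|^2\,d\mu_x=\|Xp(T)x\|^2\le\|P_\H(px)\|^2\le\int|p(\zeta)|^2\|x(\zeta)\|_\E^2\,dm(\zeta).
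\]
The functions $|p|^2$ are dense among the non-negative continuous functions, so $\mu_x$ is absolutely continuous. Now take $p(z)=\theta(rz)$ and let $r\to1$. Then $p(T)x\to\theta(T)x$, and therefore $\|X\theta(T)x\|^2=\mu_x(\bT)=\|Xx\|^2$.
\end{proof}

\begin{theorem}\label{T:inner}
Let $T$ be a contraction on a separable Hilbert space $\H$ such that $T^*$ is stable. There is a singular inner function $\theta$ such that
\[
\bigcap_{n\ge1}\ol{\theta(T)^n\H}\subset\H_0.
\]
If $T$ is not stable, then $\ol{\theta(T)\H}$ is a non-trivial hyperinvariant subspace for $T$.
\end{theorem}

\begin{proof}
Fix $h\in\H$ and $A>0$, and put $y=Xh$. Apply Lemma \ref{L:riesz} with $\varepsilon_n=\|T^{*n}y\|$, and call the resulting inner function $\vartheta$. We solve the equation $\vartheta(T)^*\xi=y$ in two ways.

First, put $\xi_k=\phi_k(T)^*y$. Then $\xi_0=e^Ay$ and
\[
\|\xi_{k+1}-\xi_k\|=\|g_k(T)^*T^{*n_k}y\|\le\varepsilon_{n_k}\|g_k\|_\infty.
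\]
So $\xi_k$ converges to a vector $\xi$ with $\|\xi-e^Ay\|\le1$. The contractions $(1/\phi_k)(T)^*$ converge to $\vartheta(T)^*$ in the weak operator topology, and they send $\xi_k$ to $y$. Hence $\vartheta(T)^*\xi=y$.

Second, Lemma \ref{L:isom} shows that for all $x\in\H$,
\[
|\langle x,y\rangle|\le\|h\|\,\|Xx\|=\|h\|\,\|X\vartheta(T)x\|\le\|h\|\,\|\vartheta(T)x\|.
\]
Hence there is a vector $\xi'$ with $\|\xi'\|\le\|h\|$ and $\vartheta(T)^*\xi'=y$.

The vector $w=e^{-A}(\xi-\xi')$ therefore lies in $\ker\vartheta(T)^*$, and
\[
\|w-y\|\le e^{-A}(1+\|h\|).
\]
Now $A$ is arbitrary, and the range of $X$ is dense in the separable space $\H_0^\perp$. So there are singular inner functions $\vartheta_j$ and vectors $w_j\in\ker\vartheta_j(T)^*$ such that the closure of $\{w_j:j\ge1\}$ contains $\H_0^\perp$.

Let $\nu_j$ be the singular measure of $\vartheta_j$, and let $\theta$ be the singular inner function with measure $\sum_j2^{-j}\nu_j/\|\nu_j\|$. Each $\vartheta_j$ divides some power $\theta^n$, and then $w_j$ is orthogonal to $\theta(T)^n\H$. This proves the inclusion.

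Finally, suppose that $\H_0\ne\H$. Then $\theta(T)\ne0$ by Lemma \ref{L:isom}. If $\theta(T)$ had dense range, so would its powers, contrary to the inclusion. The closure of the range is hyperinvariant because $\theta(T)$ commutes with the commutant of $T$.
\end{proof}

If $\H_0=\{0\}\neq\H$, the theorem gives more than one subspace. The hyperinvariant subspaces $\ol{\theta(T)^n\H}$ are non-zero and have trivial intersection, so they decrease strictly. The compression of $T$ to the orthogonal complement of the $n$-th one is annihilated by $\theta^n$. Thus $T$ is a strong limit of compressions of class $C_0$.

\section{Power bounded operators}\label{S:power}

For a power bounded operator, the function $\theta$ must be found in $\W_+$. Each step of our construction uses two analytic functions equal to $1$ at the origin. One is concentrated on roughly half of the circle, and the other is small there. It is essential that the exponents in the four estimates below match up to a term of lower order.

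\begin{lemma}\label{L:block}
There is an absolute constant $C$ with the following property. If $t\ge100$ and $\kappa,\lambda\in[t,4t]$, then there are $u,v\in\W_+$ and $\tilde u,\tilde v\in\W$ such that $u(0)=v(0)=1$, $(u-\tilde u)\tilde v=0$, and
\begin{align*}
\|u\|_\W&\le e^{\lambda+C\sqrt t},&\|\tilde u\|_\W&\le e^{-\lambda+C\sqrt t},\\
\|\tilde v\|_\W&\le e^{\kappa+C\sqrt t},&\|v-\tilde v\|_\W&\le e^{-\kappa+C\sqrt t}.
\end{align*}
\end{lemma}

\begin{proof}
Write points of $\bT$ as $e^{is}$ with $|s|\le\pi$, and put $w=t^{-1/2}$. All implied constants below are absolute. For $0\le j\le3$, choose a smooth function $\chi_j:\bT\to[0,1]$ which equals $1$ for $|s|\le\pi/2+jw$, vanishes for $|s|\ge\pi/2+(j+1)w$, and satisfies $\chi_j'=O(\sqrt t)$ and $\chi_j''=O(t)$.

The mean $c_j$ of $2\chi_j-1$ lies in $[0,3w]$. Put
\[
\rho_j=2\chi_j-1-c_j,\qquad F_j=2\sum_{n\ge1}\hat\rho_j(n)z^n.
\]
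Then $F_j\in\W_+$, $F_j(0)=0$ and $\Re F_j=\rho_j$ on $\bT$. By the Cauchy--Schwarz inequality, $\|F_j'\|_\infty=O(\|\rho_j''\|_\infty)=O(t)$. Define
\[
v=e^{\kappa F_0},\qquad\tilde v=\chi_1v,\qquad u=e^{-\lambda F_3},\qquad\tilde u=\chi_2u.
\]
Since $(1-\chi_2)\chi_1=0$, we have $(u-\tilde u)\tilde v=0$.

We have $|v|\le e^\kappa$ everywhere. On the support of $1-\chi_1$ we have $\chi_0=0$, so $|v|\le e^{-\kappa}$ there. Since $3w\lambda\le12\sqrt t$, we have $|u|\le e^{\lambda+12\sqrt t}$ everywhere. On the support of $\chi_2$ we have $\chi_3=1$, so $|u|\le e^{-\lambda+12\sqrt t}$ there.

Each of the four functions to be estimated has the form $\chi e^F$, with $|\chi|\le1$, $\chi'=O(\sqrt t)$ and $F'=O(t^2)$. By \eqref{E:wiener}, its norm in $\W$ is at most $O(t^2)$ times the maximum of $|e^F|$ on the support of $\chi$. The estimates follow.
\end{proof}

\begin{theorem}\label{T:stable}
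Let $S$ be a power bounded operator on a Banach space. Suppose that $S$ has a bounded orbit $(x_n)_{n\in\bZ}$ such that $x_0\ne0$ and $x_n\to0$ as $n\to+\infty$. Then there is $\theta\in\W_+$ such that $\theta(S)$ is neither zero nor injective.
\end{theorem}

\begin{proof}
We may assume that $\|x_n\|\le1$ for all $n$, so that the map $J$ in \eqref{E:J} is contractive. For $g\in\W$, write $g^{[N]}(z)=g(z^N)$; this function has the same norm as $g$. If $b\in\W$, $g\in\W_+$ and $g(0)=0$, then
\begin{equation}\label{E:high}
\|P_-(bg^{[N]})\|_\W\to0\quad\text{and}\quad\|J(bg^{[N]})\|\to0\qquad(N\to\infty).
\end{equation}
Indeed, it suffices to check this when $b$ is a trigonometric polynomial, of degree $D$ say. Then all frequencies of $bg^{[N]}$ are at least $N-D$, and \eqref{E:high} follows because $x_n\to0$.

Put
\[
t_k=2^kt_0,\qquad r_k=t_k^{3/4},\qquad\alpha_k=2t_k-r_k,\qquad\beta_k=3t_k+r_k.
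\]
Here $t_0\ge100$ is chosen so large that
\begin{equation}\label{E:t0}
C\sqrt{t_k}+\log2\le\frac{r_k}{20}\quad(k\ge0),\qquad\sum_{k\ge0}e^{-r_k/20}\le\frac{\|x_0\|}{4}.
\end{equation}
Since $2-2^{3/4}>0.3$, we have
\begin{equation}\label{E:growth}
\alpha_{k+1}\ge2\alpha_k+0.3\,r_k,\qquad\beta_{k+1}\le2\beta_k-0.3\,r_k.
\end{equation}
Let $\delta=e^{-\beta_0}$. We construct $\theta_k\in\W_+$ and $a_k,b_k\in\W$, starting from $a_0=1$ and $\theta_0=b_0=\delta$, such that:
\begin{enumerate}
\item[(a)] $(\theta_k-b_k)a_k=0$;
\item[(b)] $\|a_k\|_\W\le e^{\alpha_k}$ and $\|b_k\|_\W\le e^{-\beta_k}$;
\item[(c)] $\|\theta_{k+1}-\theta_k\|_\W\le e^{-r_k/20}$ and $\|J(\theta_{k+1}-\theta_k)\|\le2^{-k-2}\delta\|x_0\|$;
\item[(d)] $\|J(a_{k+1}-a_k)\|\le2e^{-r_k/20}$.
\end{enumerate}

Conditions (a) and (b) hold for $k=0$. Suppose that they hold for $k$. Apply Lemma \ref{L:block} with
\[
t=t_k,\qquad\kappa=\alpha_k+r_k/10,\qquad\lambda=\beta_k-r_k/10.
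\]
For a large integer $N$, put $q=b_k(u-1)^{[N]}$ and
\[
a_{k+1}=a_k\tilde v^{[N]},\qquad\theta_{k+1}=\theta_k+P_+q,\qquad b_{k+1}=b_k\tilde u^{[N]}-P_-q.
\]
Then
\[
\theta_{k+1}-b_{k+1}=(\theta_k-b_k)+b_k(u-\tilde u)^{[N]}.
\]
The first term is annihilated by $a_k$ and the second by $\tilde v^{[N]}$. So (a) holds for $k+1$.

By \eqref{E:t0} and \eqref{E:growth},
\begin{align*}
\|a_{k+1}\|_\W&\le\exp\big(2\alpha_k+r_k/10+C\sqrt{t_k}\big)\le e^{\alpha_{k+1}},\\
\|b_k\tilde u^{[N]}\|_\W&\le\exp\big(-2\beta_k+r_k/10+C\sqrt{t_k}\big)\le\tfrac12e^{-\beta_{k+1}}.
\end{align*}
By \eqref{E:high}, $\|P_-q\|_\W\le\frac12e^{-\beta_{k+1}}$ for large $N$. This gives (b) for $k+1$.

Since $u(0)=1$, we have $\|u-1\|_\W\le\|u\|_\W$, and so
\[
\|P_+q\|_\W\le\|q\|_\W\le\exp\big(-\beta_k+\lambda+C\sqrt{t_k}\big)\le e^{-r_k/20}.
\]
Also, $J(P_+q)=J(q)-J(P_-q)$ tends to $0$ as $N\to\infty$, by \eqref{E:high}. Thus (c) holds for large $N$.

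Finally,
\[
a_{k+1}-a_k=a_k(v-1)^{[N]}-a_k(v-\tilde v)^{[N]}.
\]
The image of the first term under $J$ tends to $0$ by \eqref{E:high}. The second term has norm at most $\exp(\alpha_k-\kappa+C\sqrt{t_k})\le e^{-r_k/20}$. Thus (d) holds for large $N$, and the construction is complete.

By (c), $\theta_k$ converges in $\W_+$ to a function $\theta$ with $\|J(\theta)-\delta x_0\|\le\delta\|x_0\|/2$. In particular, $\theta(S)x_0=J(\theta)\ne0$. By (d) and \eqref{E:t0}, $J(a_k)$ converges to a vector $x$ with $\|x-x_0\|\le\|x_0\|/2$, so $x\ne0$. By (a) and (b),
\[
\|\theta_k(S)J(a_k)\|=\|J(b_ka_k)\|\le e^{\alpha_k-\beta_k}\le e^{-t_k}.
\]
Letting $k\to\infty$ gives $\theta(S)x=0$.
\end{proof}

We now remove the assumption that the orbit tends to zero. The remaining case is handled by a classical argument \cite{Wermer,CF,Atzmon}, which we reproduce.

\begin{theorem}\label{T:main}
Let $S$ be a non-scalar power bounded operator on a Banach space. If $S$ has a bounded orbit $(x_n)_{n\in\bZ}$ with $x_0\ne0$, then $S$ has a non-trivial hyperinvariant subspace.
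\end{theorem}

\begin{proof}
If $x_n\to0$ as $n\to+\infty$, take the kernel of the operator $\theta(S)$ from Theorem \ref{T:stable}. Otherwise, Lemma \ref{L:orbit} provides a bounded orbit $(y_n)$ of $S^*$ with $y_0\ne0$. Let $J$ and $J'$ be the maps \eqref{E:J} associated with the two orbits. If $B$ commutes with $S$, then $y_k(Bx_n)$ depends only on $k+n$. Hence
\[
J'(b)\big(BJ(a)\big)=y_0\big(BJ(ab)\big)\qquad(a,b\in\W).
\]

Let $E$ be the set of points $\zeta\in\bT$ each of whose neighbourhoods contains the support of some $a\in\W$ with $J(a)\ne0$. Define $E'$ in the same way from $J'$. A partition of unity shows that $J(a)=0$ whenever the support of $a$ misses $E$, and likewise for $J'$. In particular, $E$ and $E'$ are non-empty.

Suppose that $E$ contains a point different from some point of $E'$. Then there are $a,b\in\W$ with $ab=0$, $J(a)\ne0$ and $J'(b)\ne0$. The closure of $\{BJ(a):BS=SB\}$ is a non-zero hyperinvariant subspace, and it is annihilated by $J'(b)$.

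Otherwise $E$ is a single point $\zeta$. Wiener's theorem gives $J(z-\zeta)=0$, that is, $Sx_0=\zeta x_0$. Then $\ker(S-\zeta I)$ is a non-trivial hyperinvariant subspace.
\end{proof}

\begin{corollary}\label{C:main}
Let $T$ be a non-scalar power bounded operator on a Banach space $\X$.
\begin{enumerate}
\item[\rm(i)] If $T$ is not stable, then $T^*$ has a non-trivial hyperinvariant subspace.
\item[\rm(ii)] If $\X$ is reflexive and $T$ is not of class $C_{00}$, then $T$ has a non-trivial hyperinvariant subspace.
\end{enumerate}
\end{corollary}

\begin{proof}
Part (i) follows from Lemma \ref{L:orbit} and Theorem \ref{T:main}. On a reflexive space, taking annihilators matches the hyperinvariant subspaces of $T$ with those of $T^*$. So (ii) follows by applying (i) to whichever of $T$ and $T^*$ is not stable.
\end{proof}

In particular, every quasianalytic contraction in the sense of \cite{Kerchy} has a non-trivial hyperinvariant subspace.

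\section{Commuting row contractions}\label{S:row}

Let $\M_d$ be the multiplier algebra of $H^2_d$. A commuting row contraction is \emph{absolutely continuous} if its polynomial functional calculus extends to a weak-$*$ continuous homomorphism on $\M_d$. The extension is then contractive. Every completely non-unitary commuting row contraction has this property \cite[Theorem 4.3]{CD}. Our first consequence is immediate.

\begin{corollary}
Let $T$ be an absolutely continuous commuting row contraction with no non-trivial hyperinvariant subspace. Then $\phi(T)$ is of class $C_{00}$ for every non-constant $\phi$ in the unit ball of $\M_d$.
\end{corollary}

\begin{proof}
Since $\phi^n\to0$ weak-$*$, the conclusion holds if $\phi(T)$ is a scalar. The operator $\phi(T)$ is a weak-$*$ limit of polynomials in $T$, so its hyperinvariant subspaces are hyperinvariant for $T$. Now apply Corollary \ref{C:main}.
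\end{proof}

To exploit an arbitrary spherical unitary part, we need functions which are unimodular for an arbitrary measure on the sphere. We obtain them by rotating an inner function at random. Averaging over rotations is a familiar device in function theory on the ball; see for instance \cite{RW}.

Let $\sigma$ be normalized surface measure on $\bS_d$, and let $H^2(\sigma)$ be the closure of the polynomials in $L^2(\sigma)$. Let $G$ be the unitary group of $\bC^d$, with normalized Haar measure. For every probability measure $\mu$ on $\bS_d$, Fubini's theorem gives
\begin{equation}\label{E:fubini}
\int_G\int_{\bS_d}|f\circ\gamma|^2\,d\mu\,d\gamma=\|f\|_{L^2(\sigma)}^2.
\end{equation}
In particular, if a property holds at $\sigma$-almost every point, then for almost every $\gamma$ it holds at $\gamma\zeta$ for $\mu$-almost every $\zeta$.

\begin{lemma}\label{L:schur}
Let $\Lambda$ be a linear or conjugate linear map from the polynomials into a Hilbert space. If $f$ is a polynomial with homogeneous components $f_n$, then
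\[
\int_G\|\Lambda(f\circ\gamma)\|^2\,d\gamma=\sum_n\|f_n\|_{L^2(\sigma)}^2\sum_{|\alpha|=n}\frac{n!}{\alpha!}\|\Lambda(z^\alpha)\|^2.
\]
If $\Lambda$ is the restriction of a bounded operator on $L^2(\mu)$, where $\mu$ is a probability measure on $\bS_d$, then the formula holds for all $f\in H^2(\sigma)$.
\end{lemma}

\begin{proof}
The spaces of homogeneous polynomials carry pairwise inequivalent irreducible representations of $G$. The one of degree $n$ has dimension $D_n=\binom{n+d-1}{n}$, and the functions $(D_nn!/\alpha!)^{1/2}z^\alpha$ form an orthonormal basis of it in $L^2(\sigma)$. By the Schur orthogonality relations, the coefficients of $f\circ\gamma$ in this basis are pairwise orthogonal functions of $\gamma$, and those of degree $n$ have squared norm $\|f_n\|^2/D_n$. This gives the formula.

For the last statement, both sides are continuous in $f\in H^2(\sigma)$. This follows from \eqref{E:fubini} and the identity $\sum_{|\alpha|=n}\frac{n!}{\alpha!}|z^\alpha|^2=1$ on $\bS_d$.
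\end{proof}

By the theorem of Aleksandrov \cite{Aleksandrov} and L\o w \cite{Low}, there is a non-constant bounded holomorphic function $\psi$ on $\bB_d$ whose radial limits have modulus one $\sigma$-almost everywhere. Fix such a function, normalized so that $\psi(0)=0$. Since $\int\psi^n\,d\sigma=0$ for $n\ge1$, the map $a\mapsto a\circ\psi$ is an isometry of $L^2(\bT)$ into $L^2(\sigma)$. It sends $z^nH^2$ to functions in $H^2(\sigma)$ with no homogeneous components of degree less than $n$.

The next theorem assumes no von Neumann inequality for the supremum norm.

\begin{theorem}\label{T:row}
Let $T$ be a commuting row contraction on $\H$ with a boundary vector $x$ such that $N_n(T,x)\to0$. Then $T$ has a non-trivial invariant subspace.
\end{theorem}

\begin{proof}
Let $\mu$ and $Y$ be as in \eqref{E:Y}, and put $\varepsilon_n=\sup_{j\ge n}N_j(T,x)^{1/2}$. By \eqref{E:fubini}, the formula
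\[
J(a)(\gamma)=Y(a\circ\psi\circ\gamma)
\]
defines a contraction $J:L^2(\bT)\to L^2(G;\H)$, and $J(1)$ is the constant $x$. Since $Y(z^\alpha)=T^\alpha x$, Lemma \ref{L:schur} gives
\begin{equation}\label{E:decay}
\|J(z^ng)\|\le\varepsilon_n\|g\|_\infty\qquad(g\in H^\infty).
\end{equation}

For a polynomial $f$, put $K(f)(\gamma)=(f\circ\gamma)(T)^*x$. Because $N_n(T^*,x)\le\|x\|^2$, Lemma \ref{L:schur} shows that $K$ extends to a bounded conjugate linear map from $H^2(\sigma)$ to $L^2(G;\H)$. The identity
\[
Y^*K(f)(\gamma)=\ol{f\circ\gamma}\;Y^*x
\]
holds for polynomials by \eqref{E:Y}. It extends to $f\in H^2(\sigma)$, for almost every $\gamma$, by \eqref{E:fubini} applied to a multiple of $|Y^*x|^2\mu$. Consequently, if $a\in L^\infty(\bT)$ and $b\in H^\infty$ satisfy $ab=1$ on $\bT$, then for every polynomial $p$ and almost every $\gamma$,
\begin{equation}\label{E:pair}
\big\langle p(T)J(a)(\gamma),K(b\circ\psi)(\gamma)\big\rangle=\int p\;\ol{Y^*x}\,d\mu=\langle p(T)x,x\rangle.
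\end{equation}

Choose $A$ with $e^A\|x\|>2$, and apply Lemma \ref{L:riesz}. By \eqref{E:decay}, $J(\phi_k)$ converges to some $\xi\in L^2(G;\H)$ with $\|\xi-e^Ax\|\le1$. Also, $K((1/\phi_k)\circ\psi)$ converges to $\eta=K(\theta\circ\psi)$. Put $\xi'=J(\ol\theta)$. Then $\|\xi'\|\le1$, so $\xi\ne\xi'$.

Apply \eqref{E:pair} to $(a,b)=(\phi_k,1/\phi_k)$ and pass to the limit in $L^1(G)$. Apply it also to $(a,b)=(\ol\theta,\theta)$. Since there are only countably many monomials, we find that for almost every $\gamma$ and all polynomials $p$,
\[
\langle p(T)\xi(\gamma),\eta(\gamma)\rangle=\langle p(T)x,x\rangle=\langle p(T)\xi'(\gamma),\eta(\gamma)\rangle.
\]
Choose such a $\gamma$ with $\xi(\gamma)\ne\xi'(\gamma)$. Taking $p=1$ shows that $\eta(\gamma)\ne0$. The invariant subspace generated by $\xi(\gamma)-\xi'(\gamma)$ is non-zero and orthogonal to $\eta(\gamma)$.
\end{proof}

\begin{corollary}\label{C:row}
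Let $T$ be a commuting tuple on a Hilbert space of dimension greater than one, and suppose that $T$ and $T^*$ are both row contractions. If one of them is not pure, then $T$ has a non-trivial invariant subspace.
\end{corollary}

\begin{proof}
By symmetry, we may assume that $T$ has a boundary vector $x$. By Theorem \ref{T:row}, we may also assume that $N_n(T,x)$ does not tend to $0$. Theorem \ref{T:dilation}, applied to $T^*$, then gives a spherical unitary $V$ and a non-zero operator $X$ with $XT_k=V_kX$ for all $k$.

We conclude as in \cite{Eschmeier}. Let $E$ be the spectral measure of $V$, and let $Y$ be as in \eqref{E:Y}. By the Fuglede--Putnam theorem, $E(\Delta')XY(\chi_\Delta g)=0$ for all $g\in L^2(\mu)$ whenever $\Delta$ and $\Delta'$ are disjoint Borel sets. Suppose that we can choose these sets so that $E(\Delta')X\ne0$ and $Y(\chi_\Delta L^2(\mu))\ne\{0\}$. Then the closure of the latter space is a non-trivial invariant subspace. If we cannot, then there is a point $\zeta$ such that $Y$ annihilates every function vanishing at $\zeta$. In that case $x$ is a joint eigenvector of $T$.
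\end{proof}

Call $T$ \emph{polynomially bounded} if there is a constant $M$ such that $\|p(T)\|\le M\sup_{\bB_d}|p|$ for all polynomials $p$. This includes the row contractions satisfying von Neumann's inequality over the ball, which were studied in \cite{Eschmeier}. For these tuples we obtain hyperinvariant subspaces.

\begin{theorem}\label{T:polybdd}
Let $T$ be a non-scalar, polynomially bounded, commuting row contraction. If $T$ is not pure, then it has a non-trivial hyperinvariant subspace.
\end{theorem}

\begin{proof}
Let $x$, $\mu$ and $Y$ be as in \eqref{E:Y}. The functional calculus of $T$ extends to the ball algebra with bound $M$. For almost every $\gamma$, the functions $\psi_{\gamma,j}(z)=\psi((1-1/j)\gamma z)$ converge $\mu$-almost everywhere to the unimodular function $\psi\circ\gamma$. For such $\gamma$, let $S_\gamma$ be the weak operator limit of $\psi_{\gamma,j}(T)$ along a free ultrafilter.

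The operator $S_\gamma$ commutes with the commutant of $T$. By induction on $k$, we have $\|S_\gamma^kf(T)\|\le M\|f\|_\infty$ for all $f$ in the ball algebra, so $S_\gamma$ is power bounded. Moreover, $S_\gamma Yg=Y((\psi\circ\gamma)g)$ for $g\in L^2(\mu)$. Hence $(Y((\psi\circ\gamma)^n))_{n\in\bZ}$ is a bounded orbit of $S_\gamma$ through $x$. If some $S_\gamma$ is not a scalar, Theorem \ref{T:main} gives a non-trivial hyperinvariant subspace for $S_\gamma$, and hence for $T$.

Otherwise $Y(\psi\circ\gamma)\in\bC x$ for almost every $\gamma$. Let $P$ be the projection onto $x^\perp$, and choose $n\ge1$ such that $\psi$ has a non-zero homogeneous component of degree $n$. Lemma \ref{L:schur} with $\Lambda=PY$ shows that $T^\alpha x\in\bC x$ whenever $|\alpha|=n$. So the vectors $T^\alpha x$ with $|\alpha|<n$ span a non-zero finite dimensional invariant subspace, and $T$ has a joint eigenvector. The corresponding joint eigenspace is hyperinvariant, and it is proper because $T$ is not scalar.
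\end{proof}

We end by noting what is not proved here. In one variable, Corollary \ref{C:main} leaves only the class $C_{00}$. Every operator has a non-zero multiple in that class, so what remains is the general problem. In several variables, we do not know whether every non-pure commuting row contraction on a space of dimension greater than one has a non-trivial invariant subspace. By the results above, a counterexample $T$ could not be polynomially bounded, $T^*$ could not be a row contraction, and $N_n(T,x)$ could not tend to zero for any boundary vector $x$.

\end{document}
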